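\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\QM}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\Ht}{\widetilde H}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}

\title[Rational Galois representations and modularity]{Rational Galois representations, quasimodular forms, and modularity}
\author{Claude}
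\date{Autonomous unpublished manuscript}

\begin{abstract} Let $p$ be a prime, and let $\rho$ be a two-dimensional $p$-adic Galois representation that occurs in the completed cohomology of modular curves. We prove that $\rho$ is a Tate twist of the representation of a classical eigenform as soon as its Frobenius polynomials have coefficients that are integers of a fixed number field and do not grow too fast. No hypothesis from $p$-adic Hodge theory is made. Under the usual conditions on the residual representation, this answers, for pure, odd, two-dimensional representations over $\Q$, Serre's question whether rational representations come from geometry. The proof combines a linear rate of $p$-adic approximation of Hecke eigensystems by quasimodular forms with an algebraicity criterion for $q$-series that have such a rate. We give applications to elliptic curves and to overconvergent eigenforms.
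\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro} We fix a prime $p$ and embeddings of $\overline{\Q}$ into $\C$ and $\Qpb$. The letter $F$ stands for a sufficiently large finite extension of $\Q_p$, with ring of integers $O$, and $K$ stands for a number field. Galois representations are always continuous and unramified outside a finite set of primes. We write $\Frob_\ell$ for an arithmetic Frobenius element and $\varepsilon$ for the $p$-adic cyclotomic character.
\smallskip

This paper is concerned with a question raised by Serre in 1968, see \cite[Chapter I, \S 2.3]{serre}. A $p$-adic Galois representation is called rational if almost all of its Frobenius polynomials have coefficients in $\Q$, or more generally in a fixed number field. Serre asked whether such a representation must come from the cohomology of algebraic varieties, and whether it has compatible companions at other primes.

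We study the question for semisimple representations
$$
\rho : G_{\Q} \longrightarrow \GL_2(\Qpb) ,
$$
and we put $a_\ell := \tr\rho(\Frob_\ell)$ and $d_\ell := \det\rho(\Frob_\ell)$. If $\rho$ comes from geometry, these numbers have controlled denominators and polynomial growth. We shall assume a weak form of these two necessary conditions.

\begin{dfn}\label{def:slow} We say that $\rho$ is \emph{rational of slow growth} if there are a number field $K$, an integer $c\ge 0$, and a real number $0<\alpha<\frac{1}{15}$ such that for all but finitely many primes $\ell$:
\begin{enumerate}[(a)]
\item $\ell^c a_\ell$ and $\ell^{2c} d_\ell$ belong to the ring of integers $O_K$;
\item all complex conjugates of these two numbers have absolute value at most $\exp(\ell^{\alpha})$.
\end{enumerate}
We say that $\rho$ is \emph{pure} if (a) holds and there is an integer $w$ such that, for almost all $\ell$, all conjugates of the eigenvalues of $\rho(\Frob_\ell)$ have absolute value $\ell^{w/2}$.
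\end{dfn}

For abelian semisimple representations Serre's question has a positive answer. This was shown by Serre \cite{serre} over composita of quadratic fields, and by Henniart \cite{henniart} in general, using a transcendence theorem of Waldschmidt \cite{waldschmidt}. In dimension two, the modularity theorems that we know of start from different information. They assume that $\rho$ is de Rham or Hodge--Tate at $p$, as in the work on the Fontaine--Mazur conjecture \cite{kisin}, \cite{emerton_lg}, \cite{pan}, or that $\rho$ already belongs to a compatible system \cite{kw}. If infinite ramification is allowed, Khare, Larsen and Ramakrishna \cite{klr} construct representations with pure, rational Frobenius polynomials at a set of primes of density one, and these do not come from geometry. We know of no earlier result that deduces modularity from the rationality of a single representation with large image.

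Let us call $\rho$ \emph{pro-modular} if a twist of it by a character of finite order occurs in the completed cohomology of modular curves. The precise definition is in section \ref{subsec:cohomology}. All odd irreducible $\rho$ are expected to be pro-modular, whatever their behaviour at $p$. Our main result is the following.

\begin{thmx}\label{thm:main} Suppose that $\rho$ is pro-modular and rational of slow growth. Then there are a classical eigenform $g$ of weight $k\ge 1$ and an integer $j\ge -c$ such that
$$
\rho \cong \rho_g \otimes \varepsilon^j .
$$
\end{thmx}

Here $c$ is the integer in Definition \ref{def:slow}. In particular, $\rho$ is de Rham at $p$ and lies in a compatible system. Together with known pro-modularity theorems this gives a statement whose hypotheses mention only Galois representations.

\begin{thmx}\label{thm:galois} Let $p>2$ and let $\rho$ be odd. Suppose that $\bar\rho|_{G_{\Q(\zeta_p)}}$ is absolutely irreducible, and that the semisimplification of $\bar\rho|_{G_{\Q_p}}$ is not of the form $\chi\oplus\chi$ or $\chi\oplus\chi\bar\varepsilon$. Then the following are equivalent.
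\begin{enumerate}[(i)]
\item $\rho$ is rational of slow growth.
\item $\rho$ is pure.
\item $\rho$ is a Tate twist of the representation attached to a cuspidal newform.
\end{enumerate}
\end{thmx}

This does not settle Serre's question in full. We say nothing about even representations, or about rational representations whose traces have arbitrary denominators or size.

We approach Theorem \ref{thm:main} through the $q$-series $f_\rho = \sum a_n q^n$ defined by
$$
\sum_{n\ge 1} a_n n^{-s} = \prod_{\ell\notin S} \left(1-a_\ell \ell^{-s} + d_\ell \ell^{-2s}\right)^{-1} ,
$$
where $S$ is a large finite set of primes. If $f_\rho$ were overconvergent, one could try to play its $p$-adic and complex domains of convergence against each other, as in Calegari's work on $p$-adic zeta values \cite{calegari} and in the algebraicity criteria of Andr\'e \cite{andre} and Bost \cite{bost}. But overconvergence forces a Hodge--Tate--Sen weight of $\rho$ to vanish \cite{pan}, and we have no information on these weights. We therefore use a weaker property. A $q$-series has \emph{linear rate} if, for every $m$, it is congruent modulo $p^m$ to a sum of quasimodular forms of a fixed level and of weights $O(m)$; see Definition \ref{def:rate}. With $E_k$ the Eisenstein series of level $1$, weight $k$ and constant term $1$, we prove:

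\begin{thmx}\label{thm:algebraic} Let $f=\sum a_nq^n \in O_K[[q]]$ have linear rate. Suppose that for some $0<\alpha<\frac1{15}$ and every embedding $\sigma:K\to\C$ we have $|\sigma(a_n)| \le \exp(O(n^{\alpha}))$. Then $f$ is algebraic over $K(E_2,E_4,E_6)$.
\end{thmx}

\begin{thmx}\label{thm:rate} If $\rho$ occurs in the completed cohomology of modular curves, then $f_\rho$ has linear rate.
\end{thmx}

The proof of Theorem \ref{thm:algebraic} uses a $p$-adic determinant estimate in the manner of Bombieri--Pila \cite{bp} and Heath-Brown \cite{hb}, together with Nesterenko's multiplicity estimate \cite{nesterenko}. Theorem \ref{thm:rate} is an auxiliary result. It is a quantitative form of the density of algebraic vectors in completed cohomology \cite{emerton_lg}, and it is close in spirit to the results of Pan \cite{pan} and of Graham, Pilloni and Rodrigues Jacinto \cite{gprj}, which we do not use. To pass from algebraicity to modularity we use the $\mathfrak{sl}_2$-action on quasimodular forms and the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{cdt}.

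An example in section \ref{sec:example} shows that Theorem \ref{thm:algebraic} is false for $\alpha>\frac13$. In section \ref{sec:applications} we give applications to elliptic curves and to overconvergent eigenforms.

\section{Preliminaries on quasimodular forms}\label{sec:prelim} We refer to \cite[\S 5]{zagier} for the basic facts on quasimodular forms. Let $N$ be a positive integer divisible by $p$. Denote by $\QM(N)$ the $F$-algebra of $q$-series generated by $E_2$ and the modular forms on $\Gamma_1(N)$ with coefficients in $F$. It is graded by the weight, with $E_2$ in weight $2$. Let $\QM_w(N)$ be the sum of the graded pieces of weight at most $w$. For $w\ge 1$ we have
\begin{equation}\label{eq:dim}
\dim_F \QM_w(N) \ll_N w^3 .
\end{equation}
The operator $\theta = q\,\frac{d}{dq}$ preserves $\QM(N)$ and raises the weight by $2$.

We give $O[[q]][1/p]$ the supremum norm of the coefficients, and we write $\widehat{\QM}(N)$ for the closure of $\QM(N)$ in it. This is an integral domain.

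\begin{dfn}\label{def:rate} A series $f\in O[[q]][1/p]$ has \emph{linear rate} at level $N$ if there is a constant $C$ such that for every $m\ge1$ there is $f_m\in\QM_{Cm}(N)$ with
$$
f-f_m\in p^m O[[q]] .
$$
\end{dfn}

No bound is imposed on the denominators of the homogeneous components of $f_m$.

\begin{prop}\label{prop:monomials} Let $f\in O[[q]]$ have linear rate at level $N$. There is a constant $C'$ such that, for all $m,w\ge 1$, every monomial of degree at most $w$ in $f,E_2,E_4,E_6$ is congruent modulo $p^m$ to an element of $\QM_{C'(m+w)}(N)\cap O[[q]]$.
\end{prop}

\begin{proof} Put $b_0 := f_1$ and $b_i := (f_{i+1}-f_i)/p^i$ for $i\ge1$. Then $f=\sum_{i\ge 0} p^ib_i$ with $b_i\in \QM_{C(i+1)}(N)\cap O[[q]]$. Modulo $p^m$, the power $f^a$ is the sum of the terms $p^{i_1+\cdots+i_a}b_{i_1}\cdots b_{i_a}$ with $i_1+\cdots+i_a<m$, and these lie in $\QM_{C(m+a)}(N)$. The remaining factors of the monomial have integer coefficients and total weight at most $6w$.
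\end{proof}

For $z\in 1+N\Z_p$ let $[z]$ be the automorphism of $\QM(N)$ that multiplies the piece of weight $k$ by $z^k$.

\begin{thm}[Katz]\label{thm:katz} The automorphism $[z]$ is an isometry. Hence it extends to a ring automorphism of $\widehat{\QM}(N)$.
\end{thm}

Indeed, the generators of $\QM(N)$ are generalized $p$-adic modular functions, up to powers of $p$, and $[z]$ is the diamond action on the ring of such functions. It preserves the norm by the $q$-expansion principle. See \cite{katz_higher} and \cite[Chapter I]{gouvea}.

We shall also need the following special case of \cite[Theorem 3]{nesterenko}. Here and below, $\ord$ is the order of vanishing at $q=0$.

\begin{thm}[Nesterenko]\label{thm:nesterenko} There is a constant $c_0\ge 2$ such that for every $w\ge 1$ and every non-zero $P\in\C[X,Y,Z]$ of degree at most $w$ we have
$$
\ord P(E_2,E_4,E_6) \le c_0 w^3 .
$$
\end{thm}

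In particular, $E_2,E_4,E_6$ are algebraically independent.

\section{Hecke eigensystems and completed cohomology}\label{sec:hecke}

\subsection{Completed cohomology}\label{subsec:cohomology} Let $N_0\ge 5$ be prime to $p$, and let $S$ be a finite set of primes containing the divisors of $N_0p$. Let $\HH$ be the polynomial ring over $O$ in variables $T_\ell,D_\ell$ for the primes $\ell\notin S$. Define $T_n\in\HH$ for all $n\ge1$ by
$$
\sum_{n\ge1} T_n n^{-s} = \prod_{\ell\notin S}\left(1-T_\ell\ell^{-s}+D_\ell\ell^{-2s}\right)^{-1} .
$$
An \emph{eigensystem} is an $O$-algebra homomorphism $\lambda:\HH\to\Qpb$. We attach to it the series
$$
f_\lambda := \sum_{n\ge 1}\lambda(T_n)q^n .
$$

Put $\Gamma:=\Gamma_1(N_0)$ and $G:=\GL_2(\Z_p)$, and let $\CC$ be the Banach space of continuous functions $G\to F$. Integer matrices $\gamma$ of determinant prime to $p$ act on $\CC$ on the right, by $(\varphi|\gamma)(x)=\varphi(\gamma x)$. This commutes with the action of $G$ by right translation. Put
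$$
\Ht := H^1(\Gamma,\CC) .
$$
By Shapiro's lemma, this is Emerton's completed cohomology \cite{emerton_int} of tame level $\Gamma_1(N_0)$. We let $T_\ell$ act through the double coset of $\left(\begin{smallmatrix}1&0\\0&\ell\end{smallmatrix}\right)$. We let $D_\ell$ act as $\ell$ times the double coset of $\ell\sigma_\ell$, where $\sigma_\ell\in\Gamma_0(N_0)$ represents the diamond operator $\langle\ell\rangle$. On modular forms of weight $k$ the same definitions give the usual $T_\ell$, and $D_\ell=\ell^{k-1}\langle\ell\rangle$.

\begin{dfn} An eigensystem $\lambda:\HH\to O$ \emph{occurs in} $\Ht$ if its eigenspace in $\Ht$ is non-zero. The representation $\rho$ \emph{occurs in completed cohomology} if, for some $N_0$, $S$ and $F$, the eigensystem $T_\ell\mapsto a_\ell$, $D_\ell\mapsto d_\ell$ occurs in $\Ht$.
\end{dfn}

The twist of finite order in our definition of pro-modularity serves only to pass from an arbitrary tame level to one of the form $\Gamma_1(N_0)$.

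The group $\Gamma$ is free, say on $s$ generators. Evaluation on the generators identifies the $1$-cocycles with values in any $\Gamma$-module $M$ with $M^s$. Thus $\Ht$ is the cokernel of a continuous $G$-equivariant map $\CC\to\CC^s$. We use the following facts, see \cite[\S 3]{st_banach} and \cite[Theorem 7.1]{st_algebras}.

\begin{thm}[Schneider--Teitelbaum]\label{thm:st} Continuous equivariant maps between admissible Banach representations of $G$ have closed image. Closed subrepresentations of admissible Banach representations, and quotients by them, are admissible. In an admissible Banach representation the locally analytic vectors are dense, and passing to locally analytic vectors is an exact functor.
\end{thm}

As $\CC$ is admissible, $\Ht$ is an admissible Banach representation for the quotient norm. Its unit ball is the image of the cohomology of the $O$-valued functions. So the elements of $\HH$ act on $\Ht$ with norm at most $1$, and they commute with $G$.

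\subsection{A Schwarz lemma for Hecke operators}\label{subsec:schwarz} Let $g$ be an eigenform for $\HH$ on $\Gamma$, cuspidal or not, with coefficients in $\Qpb$. Let $k\ge2$ be its weight, $\chi$ its nebentypus and $b_\ell$ its $T_\ell$-eigenvalue. For $i\ge0$ define an eigensystem $x_{g,i}$ by
$$
x_{g,i}(T_\ell) := \ell^i b_\ell ,\qquad x_{g,i}(D_\ell) := \chi(\ell)\ell^{k+2i-1} .
$$
Let $X_w$ be the finite set of the $x_{g,i}$ with $k+2i\le w+2$, and let $I_w\subset\HH$ be the intersection of their kernels.

\begin{lem}\label{lem:polynomials} Let $P_w\subset\CC$ be the space of polynomials of degree at most $w$ in the four matrix entries. Then $I_w$ annihilates $H^1(\Gamma,P_w)$.
\end{lem}

\begin{proof} Under left translation, $P_w$ is a direct sum of representations $\mathrm{Sym}^{k-2}\otimes\det^i$ with $k\ge2$, $i\ge0$ and $k-2+2i\le w$. By the Eichler--Shimura isomorphism, $\HH$ acts semisimply on $H^1(\Gamma,\mathrm{Sym}^{k-2})$, through the systems $x_{g,0}$ with $g$ of weight $k$. The twist by $\det^i$ multiplies $T_\ell$ by $\ell^i$ and $D_\ell$ by $\ell^{2i}$.
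\end{proof}

\begin{prop}\label{prop:schwarz} Suppose that $\lambda$ occurs in $\Ht$. Then there is a positive integer $C$ such that $\lambda(I_{Cm})\subset p^mO$ for all $m\ge1$.
\end{prop}

\begin{proof} The $\lambda$-eigenspace is a non-zero closed subrepresentation of $\Ht$. By Theorem \ref{thm:st} it contains a locally analytic vector $v\ne0$, and $v$ is the image of a locally analytic vector of $\CC^s$. So $v$ is represented by locally analytic functions $\varphi_1,\ldots,\varphi_s$ on $G$.

Extend these functions by zero to the space $\Z_p^4$ of all matrices. By Amice's theorem (\cite{amice}, \cite[III.1.3]{lazard}), the Mahler coefficients of a locally analytic function on $\Z_p^4$ decay exponentially in the total degree. We truncate the Mahler expansions. This gives constants $A,\eta>0$ such that, for every $w$, each $\varphi_\nu$ lies within distance $Ap^{-\eta w}$ of $P_w$.

Since $\Gamma$ is free, every element of $P_w^s$ is a cocycle. Hence there is a class $v_w$ in the image of $H^1(\Gamma,P_w)$ with $\|v-v_w\|\le Ap^{-\eta w}$. For $t\in I_w$ we have $tv_w=0$ by Lemma \ref{lem:polynomials}, and therefore
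$$
|\lambda(t)|\cdot\|v\| = \|t(v-v_w)\| \le Ap^{-\eta w} .
$$
The claim follows on taking $w=Cm$ with $C$ large.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:rate}} We prove a slightly more precise statement.

\begin{prop}\label{prop:rate} Suppose that $\lambda$ occurs in $\Ht$, and put $N:=N_0\prod_{\ell\in S}\ell^2$. Then $f_\lambda$ has linear rate at level $N$, and
$$
[\ell]f_\lambda = \ell\,\lambda(D_\ell) f_\lambda
$$
for every prime $\ell\equiv1\pmod N$.
\end{prop}

\begin{proof} Let $x=x_{g,i}$. The series $f_{x_{g,0}}$ is obtained from a newform or a primitive Eisenstein series (possibly a multiple of $E_2$) by deleting the terms $q^n$ with $n$ divisible by a prime of $S$. It is therefore a modular form of weight $k$ on $\Gamma_1(N)$. So $f_x=\theta^if_{x_{g,0}}$ is quasimodular of level $N$ and weight $k+2i$. For a prime $\ell\equiv1\pmod N$ this gives
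\begin{equation}\label{eq:weight}
[\ell]f_x=\ell^{k+2i}f_x=\ell\,x(D_\ell)f_x .
\end{equation}

Let $m\ge1$ and $w:=Cm$, with $C$ as in Proposition \ref{prop:schwarz}. The ring $\HH/I_w$ is a finite free $O$-module, and $\lambda \bmod p^m$ factors through it. We can thus choose an $O$-linear map $\mu:\HH/I_w\to O$ with $\mu\equiv\lambda\pmod{p^m}$. The set $X_w$ is stable under $\mathrm{Gal}(\Qpb/F)$, so it is the set of all characters of the \'etale $F$-algebra $(\HH/I_w)[1/p]$. Consequently $\mu=\sum_{x\in X_w}c_x\,x$ for some $c_x\in\Qpb$. Put
$$
f_m := \sum_{x\in X_w}c_xf_x=\sum_{n\ge1}\mu(T_n)q^n .
$$
This series lies in $\QM_{w+2}(N)\otimes_F\Qpb$ and has coefficients in $O$, so it lies in $\QM_{w+2}(N)$. It is congruent to $f_\lambda$ modulo $p^m$. Hence $f_\lambda$ has linear rate.

By \eqref{eq:weight} we also have
$$
[\ell]f_m=\ell\sum_{n\ge1}\mu(D_\ell T_n)q^n\equiv\ell\,\lambda(D_\ell)f_\lambda\pmod{p^m} .
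$$
The second claim follows from Theorem \ref{thm:katz} by letting $m\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:algebraic}} Let $f$ be as in the theorem, with $K\subset F$. In this subsection implied constants may depend on $f$, $K$, $p$ and $\alpha$.

Let $A_w\subset K[[q]]$ be the $K$-span of the monomials of degree at most $w$ in $f,E_2,E_4,E_6$. Let $r(w,M)$ be the dimension of the image of $A_w$ in $K[[q]]/(q^M)$. Equivalently, $r(w,M)$ is the number of integers below $M$ that are the order of some element of $A_w$.

\begin{lem}\label{lem:rank} For integers $M\ge w\ge1$ we have $r(w,M)\ll w^3(M/w)^{3\alpha}$.
\end{lem}

\begin{proof} Put $H:=w(M/w)^{\alpha}$, and note that $H\ge w$ and $H\ge M^{\alpha}\gg\log M$. The growth hypothesis gives
\begin{equation}\label{eq:majorant}
\sum_{n\ge0}|\sigma(a_n)|e^{-ny}\le\exp\left(O\big(y^{-\alpha/(1-\alpha)}\big)\right)\qquad(0<y\le1)
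\end{equation}
for every $\sigma$. The same bound holds for $E_2,E_4,E_6$. So if $n<M$, every conjugate of the coefficient of $q^n$ in a monomial of degree at most $w$ is bounded by
$$
\exp\left(My+O\big(wy^{-\alpha/(1-\alpha)}\big)\right) .
$$
For $y=(w/M)^{1-\alpha}$ this is $\exp(O(H))$.

Let $r:=r(w,M)$. We can choose $r$ monomials and $r$ indices $n<M$ such that the matrix of the corresponding coefficients has a non-zero determinant $\xi\in O_K$. As $r!\le M^r$, there is a constant $C_1$ with
$$
\log|N_{K/\Q}(\xi)|\le C_1rH .
$$

Now let $m\ge1$ and $e:=\dim\QM_{C'(m+w)}(N)$. By Proposition \ref{prop:monomials} our matrix has the form $Y+p^mZ$, where $Y$ and $Z$ have entries in $O$ and $Y$ has rank at most $e$. Expand the determinant multilinearly in the rows. The terms with more than $e$ rows from $Y$ vanish, so $\xi$ has $p$-adic valuation at least $m(r-e)$. The same is then true of the non-zero integer $N_{K/\Q}(\xi)$, and so
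$$
m(r-e)\log p\le C_1rH .
$$
Taking $m:=\lceil 2C_1H/\log p\rceil$ we obtain $r\le 2e$. By \eqref{eq:dim}, $e\ll(m+w)^3\ll H^3$.
\end{proof}

To bound $\dim A_w$ we need to know that no element of $A_w$ vanishes to a very high order. We have no differential equation for $f$. However, an element of high order would produce so many different orders that Lemma \ref{lem:rank} would fail in a larger degree.

\begin{lem}\label{lem:zero} Every non-zero $h\in A_w$ satisfies $\ord h\ll w^{1+2/(1-9\alpha)}$.
\end{lem}

\begin{proof} Put $M:=\ord h$. We may assume that $M>c_0w^3$, with $c_0$ as in Theorem \ref{thm:nesterenko}. Let $T\ge1$ be the largest integer with $c_0(Tw)^3<M$, so that
\begin{equation}\label{eq:T}
M\le 8c_0T^3w^3 .
\end{equation}

The polynomials of degree at most $Tw$ in $E_2,E_4,E_6$ form a space $B$ of dimension at least $(Tw)^3/6$. Its non-zero elements thus have at least $(Tw)^3/6$ different orders, and all of these are less than $M$ by Theorem \ref{thm:nesterenko}. For $0\le t<T$ and non-zero $b\in B$, the product $h^tb$ lies in $A_{2Tw}$ and has order $tM+\ord b<TM$. Different pairs $(t,\ord b)$ give different orders. As $M\ge2w$, Lemma \ref{lem:rank} applies and gives
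$$
T\cdot\frac{(Tw)^3}{6}\le r(2Tw,TM)\ll(Tw)^3(M/w)^{3\alpha} .
$$
So $T\ll(M/w)^{3\alpha}$. Inserting this in \eqref{eq:T} we find $(M/w)^{1-9\alpha}\ll w^2$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebraic}] By Lemma \ref{lem:zero} we have $\dim A_w=r(w,M)$ for some $M\ge w$ with $M/w\ll w^{2/(1-9\alpha)}$. Lemma \ref{lem:rank} then gives
$$
\dim A_w\ll w^{3+6\alpha/(1-9\alpha)} .
$$
The exponent is less than $4$ because $\alpha<\frac1{15}$. If $f$ were transcendental over $K(E_2,E_4,E_6)$, we would have $\dim A_w=\binom{w+4}{4}$ for all $w$.
\end{proof}

\subsection{Some differential algebra}\label{subsec:algebra} Put $\RR:=\C(E_2,E_4,E_6)$, and let $\overline{\RR}$ be its algebraic closure in the field $\bigcup_n\C((q^{1/n}))$ of Puiseux series. Besides $\theta$, the field $\RR$ carries the derivations
$$
W:=2E_2\frac{\partial}{\partial E_2}+4E_4\frac{\partial}{\partial E_4}+6E_6\frac{\partial}{\partial E_6},\qquad\delta:=\frac{\partial}{\partial E_2} .
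$$
All three extend uniquely to $\overline{\RR}$. We have $W\theta-\theta W=2\theta$, since $\theta$ raises weights by $2$.

A non-zero modular form $h$ of weight $k$ on a congruence subgroup lies in $\overline{\RR}$ and satisfies
\begin{equation}\label{eq:modular}
Wh=kh,\qquad\delta h=0 .
\end{equation}
Indeed, $h^{12}/\Delta^k$ is algebraic over $\C(E_4^3/\Delta)$, and so it is killed by $W$ and $\delta$.

For $u,t\in\Q$ with $u>0$, let $\pi_{u,t}$ be the automorphism $q^x\mapsto e^{2\pi itx}q^{ux}$ of the field of Puiseux series. With $q=e^{2\pi i\tau}$, it is the substitution $\tau\mapsto u\tau+t$.

\begin{lem}\label{lem:commute} The automorphism $\pi=\pi_{u,t}$ maps $\overline{\RR}$ into itself, and on $\overline{\RR}$ we have
$$
W\pi=\pi W,\qquad\delta\pi=u^{-1}\pi\delta,\qquad\theta\pi=u\,\pi\theta .
$$
\end{lem}

\begin{proof} The series $u\,\pi E_2-E_2$, $\pi E_4$ and $\pi E_6$ are modular forms of weights $2$, $4$ and $6$ on a congruence subgroup. So $\pi(\RR)\subset\overline{\RR}$, and hence $\pi(\overline{\RR})\subset\overline{\RR}$. By \eqref{eq:modular}, the first two identities hold on $E_2,E_4,E_6$. In each of them both sides are $\C$-linear derivations along $\pi$, so they agree on $\RR$ and then on $\overline{\RR}$. The third identity is clear.
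\end{proof}

On Laurent series in $q$, the operators
$$
U_\ell:=\frac1\ell\sum_{b=0}^{\ell-1}\pi_{1/\ell,\,b/\ell},\qquad V_\ell:=\pi_{\ell,0}
$$
send $\sum c_nq^n$ to $\sum c_{\ell n}q^n$ and $\sum c_nq^{\ell n}$, respectively.

\begin{lem}\label{lem:eigen} Let $\lambda$ be an eigensystem such that $a_\ell:=\lambda(T_\ell)$ and $d_\ell:=\lambda(D_\ell)$ are algebraic numbers and $d_\ell\ne0$, for all $\ell\notin S$. Write $f=f_\lambda=\sum a_nq^n$, and suppose that $f\in\overline{\RR}$. Then there are $\kappa,\nu\in\C$ with
$$
Wf=\kappa f,\qquad\delta f=\nu\sum_{n\ge1}n^{-1}a_nq^n .
$$
\end{lem}

\begin{proof} The series $f$ is a solution of the linear system
$$
\pi_{1,1}h=h,\qquad U_\ell h=0\quad(\ell\in S),\qquad U_\ell h+d_\ell V_\ell h=a_\ell h\quad(\ell\notin S) .
$$
Let $h$ be any Puiseux series solving this system. The first equation says that $h=\sum c_nq^n$ is a Laurent series in $q$. The others give $c_0=0$ and $c_{\pm n}=c_{\pm1}a_n$ for $n\ge1$. As $a_\ell^2-a_{\ell^2}=d_\ell\ne0$, infinitely many $a_n$ are non-zero, and so $c_{-1}=0$. Thus $h$ is a multiple of $f$.

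By Lemma \ref{lem:commute}, the operators $W$ and $\theta\delta$ commute with all $\pi_{u,t}$. Hence $Wf$ and $\theta\delta f$ are multiples of $f$. The same lemma shows that $\delta f$ is fixed by $\pi_{1,1}$ and killed by $U_p$. So $\delta f$ is a Laurent series without constant term, and it is determined by $\theta\delta f$.
\end{proof}

Put $\RR_K:=K(E_2,E_4,E_6)$. A series in $K[[q]]\cap\overline{\RR}$ is algebraic over $\RR_K$, because elements of $K[[q]]$ that are linearly dependent over $\C$ are so over $K$. The first part of the next lemma is Eisenstein's classical argument.

\begin{lem}\label{lem:denominators} Let $g=\sum b_nq^n\in K[[q]]\cap\overline{\RR}$.
\begin{enumerate}[(i)]
\item There is an integer $M\ge1$ such that $b_n\in O_K[1/M]$ for all $n$.
\item If $n^jb_n\in O_K$ for some $j\ge0$ and all $n\ge 1$, then $g$ has bounded denominators.
\end{enumerate}
\end{lem}

\begin{proof} Let $P$ be a non-zero polynomial over $O_K[E_2,E_4,E_6]\subset O_K[[q]]$ of least degree with $P(g)=0$.

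(i) Write $P'(g)=bq^s+\cdots$ with $b\ne0$. For $n>s$, the vanishing of the coefficient of $q^{n+s}$ in $P(g)$ expresses $b\,b_n$ as a polynomial over $O_K$ in $b_0,\ldots,b_{n-1}$. So all $b_n$ lie in $O_K[1/b,b_0,\ldots,b_s]$.

(ii) By (i) it suffices to bound the $b_n$ at each finite place separately. At such a place, the hypothesis shows that the Gauss norms $|g|_t:=\max_n|b_n|t^n$ are finite for $0<t<1$. These norms are multiplicative. If $a$ is the leading coefficient of $P$, the equation $P(g)=0$ therefore gives $|g|_t\le1/|a|_t$. The right hand side is non-increasing in $t$, and we let $t\to1$.
\end{proof}

\subsection{From algebraicity to modularity}\label{subsec:modularity} We use the following result, which is the main theorem of \cite{cdt}.

\begin{thm}[Calegari--Dimitrov--Tang]\label{thm:cdt} A holomorphic modular form of integral weight on a subgroup of finite index of $\SL_2(\Z)$ whose $q$-expansion lies in $\Z[[q]]$ is a modular form on a congruence subgroup.
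\end{thm}

\begin{prop}\label{prop:engine} Let $\lambda$ be an eigensystem, and put $a_\ell:=\lambda(T_\ell)$, $d_\ell:=\lambda(D_\ell)$ and $f:=f_\lambda$. Let $N$ be divisible by the primes in $S$, and let $0<\alpha<\frac1{15}$. Assume:
\begin{enumerate}[(a)]
\item for all $\ell\notin S$ we have $a_\ell,d_\ell\in O_K$ and $d_\ell\ne0$, and all conjugates of $a_\ell$ and $d_\ell$ have absolute value at most $\exp(\ell^\alpha)$;
\item $f$ has linear rate at level $N$, and $[\ell]f=\ell d_\ell f$ for all primes $\ell\equiv1\pmod N$.
\end{enumerate}
Then there are an integer $j\ge0$ and a classical eigenform $g$, of weight $k\ge1$ and nebentypus $\chi$, such that for almost all $\ell$,
$$
a_\ell=\ell^ja_\ell(g),\qquad d_\ell=\chi(\ell)\ell^{k+2j-1} .
$$
\end{prop}

\begin{proof} Write $f=\sum a_nq^n$. The conjugates of the roots of $X^2-a_\ell X+d_\ell$ are bounded by $2\exp(\ell^\alpha)$. Hence those of $a_{\ell^e}$ are bounded by $\exp(3e\ell^\alpha)$, and those of $a_n$ by $\exp(3n^\alpha\log_2n)$. After increasing $\alpha$ slightly we can apply Theorem \ref{thm:algebraic}, and we get $f\in\overline{\RR}$. By Lemma \ref{lem:eigen}, $Wf=\kappa f$ for some $\kappa\in\C$. As $Wf\in\RR_K(f)\subset K((q))$, we have $\kappa\in K$.
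\smallskip

\noindent\emph{Step 1: $\kappa$ is an integer.} Let $X^e+\sum_{i=1}^er_iX^{e-i}$ be the minimal polynomial of $f$ over $\RR_K$. Applying $W$ to the equation of $f$ gives
$$
\sum_{i=1}^e(Wr_i-i\kappa r_i)f^{e-i}=0 ,
$$
so $Wr_i=i\kappa r_i$ for all $i$. A non-zero eigenvector of $W$ in $\RR_K$ is a quotient of polynomials that are homogeneous for the weight. Indeed, if it is $a/b$ in lowest terms, then $a$ divides $Wa$ and $b$ divides $Wb$. Since $r_e\ne0$, it follows that $e\kappa\in\Z$ and $[\ell]r_e=\ell^{e\kappa}r_e$ for primes $\ell\equiv1\pmod N$.

By Theorem \ref{thm:katz}, $[\ell]$ is an automorphism of the fraction field of $\widehat{\QM}(N)$. It preserves $\RR_K$ and sends $f$ to $\ell d_\ell f$. The constant term of the minimal polynomial of $\ell d_\ell f$ is therefore equal both to $[\ell]r_e$ and to $(\ell d_\ell)^er_e$. Thus
\begin{equation}\label{eq:det}
(\ell d_\ell)^e=\ell^{e\kappa}\qquad\text{for all primes }\ell\equiv1\pmod N .
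\end{equation}
Choosing such an $\ell$ unramified in $K$ and taking valuations at a place above it, we find $\kappa\in\Z$.
\smallskip

\noindent\emph{Step 2: removing $E_2$.} For $j\ge0$ put $g_j:=\sum n^{-j}a_nq^n$. This is the series of the eigensystem $T_\ell\mapsto\ell^{-j}a_\ell$, $D_\ell\mapsto\ell^{-2j}d_\ell$. If $g_j\in\overline{\RR}$, then by Lemma \ref{lem:denominators} (i) the number
$$
\ell^{-2j}d_\ell=(\ell^{-j}a_\ell)^2-\ell^{-2j}a_{\ell^2}
$$
is integral above $\ell$ for all large $\ell$. By \eqref{eq:det} this forces $2j\le\kappa-1$.

So there is a largest $j\ge0$ with $g_j\in\overline{\RR}$. Put $g:=g_j$ and $k:=\kappa-2j\ge1$. By Lemma \ref{lem:eigen}, $\delta g$ is a multiple of $g_{j+1}$. As $\delta g\in\overline{\RR}$, the maximality of $j$ gives $\delta g=0$. By the same lemma $g$ is an eigenvector of $W$, and $f=\theta^jg$ shows that $Wg=kg$.
\smallskip

\noindent\emph{Step 3: $g$ is a modular form.} Let $X^{e'}+\sum s_iX^{e'-i}$ be the minimal polynomial of $g$ over $\RR_K$. As in Step 1 we find $\delta s_i=0$ and $Ws_i=iks_i$. So $s_i$ is a quotient of homogeneous polynomials in $E_4,E_6$, and it is a meromorphic modular form of weight $ik$ on $\SL_2(\Z)$.

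Let $\sigma:K\to\C$ be an embedding. By \eqref{eq:majorant}, $g^\sigma$ is a holomorphic function on the upper half plane. For every $\gamma\in\SL_2(\Z)$, the function $g^\sigma|_k\gamma$ is a root of $X^{e'}+\sum s_i^\sigma X^{e'-i}$. There are only finitely many such roots, so $g^\sigma$ is invariant in weight $k$ under a subgroup of finite index. Each $g^\sigma|_k\gamma$ is then periodic. By \eqref{eq:majorant} it is bounded by $\exp(O(y^{\alpha/(1-\alpha)}))=\exp(o(y))$ as $y=\operatorname{Im}\tau\to\infty$, so it has no Fourier coefficients of negative index. Hence $g^\sigma$ is holomorphic at the cusps.

By Lemma \ref{lem:denominators} (ii), $g$ has bounded denominators. We can thus choose a $\Q$-basis of $K$ such that for each of its elements $\beta$ the series $\sum_\sigma\sigma(\beta)g^\sigma$ lies in $\Z[[q]]$. By Theorem \ref{thm:cdt} these series are modular forms on congruence subgroups, and $g$ is a linear combination of them. As $g$ has period $1$, it lies in $M_k(\Gamma_1(M))$ for some $M$, which we take divisible by $N$.
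\smallskip

\noindent\emph{Step 4: $g$ is an eigenform.} Let $\ell\nmid M$. We have $U_\ell g+\ell^{-2j}d_\ell V_\ell g=\ell^{-j}a_\ell g$, so the classical Hecke operator satisfies
$$
T_\ell g-\ell^{-j}a_\ell g=V_\ell h,\qquad h:=\ell^{k-1}\langle\ell\rangle g-\ell^{-2j}d_\ell g .
$$
Both $h$ and $V_\ell h$ have level $M$ and positive weight, and $\ell\nmid M$. This forces $h=0$, by \cite[Theorem 4.6.4]{miyake} applied to each nebentypus component. Thus $g$ is an eigenform for $T_\ell$ and $\langle\ell\rangle$, with the required eigenvalues.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:galois}}

\begin{proof}[Proof of Theorem \ref{thm:main}] Twisting by a character of finite order affects neither the conclusion nor, after enlarging $K$, the conditions of Definition \ref{def:slow}. So we may assume that $\rho$ itself occurs in $\Ht$.

Multiplication by the function $\det^c$ is an automorphism of the $\Gamma$-module $\CC$. On cohomology it multiplies the eigenvalues of $T_\ell$ by $\ell^c$ and those of $D_\ell$ by $\ell^{2c}$. Hence the eigensystem $\lambda$ of $\rho\otimes\varepsilon^c$ also occurs in $\Ht$. After enlarging $S$, it satisfies hypothesis (a) of Proposition \ref{prop:engine}. It satisfies hypothesis (b) by Proposition \ref{prop:rate}. So there are an eigenform $g$ and an integer $j'\ge0$ such that $\rho\otimes\varepsilon^c$ and $\rho_g\otimes\varepsilon^{j'}$ have the same Frobenius polynomials at almost all primes. They are isomorphic by the theorems of Chebotarev and Brauer--Nesbitt.
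\end{proof}

For Theorem \ref{thm:galois} we need the following consequence of \cite[Theorems 1.2.1 and 1.2.3]{emerton_lg}. It rests on work of B\"ockle, Diamond--Flach--Guo, Khare--Wintenberger and Kisin.

\begin{thm}[Emerton]\label{thm:emerton} Let $p>2$, and let $\rho$ be odd with $\bar\rho$ as in Theorem \ref{thm:galois}. Then $\rho$ is pro-modular.
\end{thm}

The hypotheses are stable under twists and duality, so the normalization of the Hecke action plays no role here.

\begin{proof}[Proof of Theorem \ref{thm:galois}] The implication (iii) $\Rightarrow$ (ii) is the Ramanujan--Petersson conjecture, proved by Deligne and, in weight one, by Deligne and Serre. The implication (ii) $\Rightarrow$ (i) is immediate. If (i) holds, Theorems \ref{thm:emerton} and \ref{thm:main} give $\rho\cong\rho_g\otimes\varepsilon^j$. As $\rho$ is irreducible, $g$ is cuspidal, and we can replace it by the associated newform.
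\end{proof}

\begin{remark} The conditions on $p$ and $\bar\rho$ in Theorem \ref{thm:galois} enter only through Theorem \ref{thm:emerton} and the irreducibility of $\rho$. For $p=2$, the preprint \cite{openai} states that every odd, absolutely irreducible $\rho$ defines a point of the completed Hecke algebra. For the passage from such points to eigenvectors in completed cohomology, see \cite[\S 6]{pan}. We do not rely on these results.
\end{remark}

\section{An example}\label{sec:example} We show that Theorem \ref{thm:algebraic} fails for every $\alpha>\frac13$.

There are at least $i^3/6$ monomials of degree at most $i$ in $E_2,E_4,E_6$, and the coefficient of $q^n$ in each of them is bounded by $(n+2)^{O(i)}$. By Siegel's lemma, for every large $i$ there is a non-zero $\Z$-linear combination $h_i$ of these monomials, with coefficients bounded by $i^{O(i)}$, such that $\ord h_i\ge i^3/13$. The coefficient of $q^n$ in $h_i$ vanishes unless $i\le(13n)^{1/3}$. It is therefore bounded by $\exp(O(n^{1/3}\log n))$, uniformly in $i$.

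Choose an infinite set $J$ of indices on which $\ord h_i$ is strictly increasing. For $I\subset J$ put
$$
f_I:=\sum_{i\in I}p^ih_i\in\Z[[q]] .
$$
Each $f_I$ has linear rate and coefficients bounded by $\exp(O(n^{1/3}\log n))$. Different sets $I$ give different series, while only countably many series are algebraic over $\Q(E_2,E_4,E_6)$. So almost all $f_I$ are transcendental over this field. The best exponent in Theorem \ref{thm:algebraic} thus lies between $\frac1{15}$ and $\frac13$, and we have not determined it.

\section{Applications}\label{sec:applications} We first characterize the Tate modules of elliptic curves by their Frobenius traces.

\begin{cor} Let $p$ and $\bar\rho$ be as in Theorem \ref{thm:galois}, and let $\det\rho=\varepsilon$. Suppose that $a_\ell\in\Z$ and $|a_\ell|\le\exp(\ell^{1/16})$ for almost all $\ell$. Then $\rho\cong V_p(A)\otimes\Qpb$ for an elliptic curve $A$ over $\Q$. In particular, $|a_\ell|\le2\sqrt\ell$ for almost all $\ell$.
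\end{cor}

\begin{proof} By Theorems \ref{thm:emerton} and \ref{thm:main}, with $c=0$, we have $\rho\cong\rho_g\otimes\varepsilon^j$ for a cuspidal newform $g$ of weight $k\ge1$ and some $j\ge0$. Comparing determinants shows that $g$ has trivial nebentypus and that $k+2j=2$. So $k=2$ and $j=0$. The form $g$ has rational eigenvalues, and the Eichler--Shimura construction gives $A$.
\end{proof}

For overconvergent eigenforms the linear rate can be read off from the Katz expansion. So no hypothesis on the residual representation or on the slope is needed.

\begin{cor} Let $p\ge5$. Let $h$ be an overconvergent modular form of weight $k_0\in\Z$, tame level $\Gamma_1(N_0)$ and nebentypus $\chi_0$, with $a_1(h)=1$. Suppose that $T_\ell h=a_\ell h$ for almost all $\ell$, and that the numbers $\ell^ca_\ell$ satisfy (a) and (b) of Definition \ref{def:slow}. Then there are a classical eigenform $g$ and $j\in\Z$ with $a_\ell=\ell^ja_\ell(g)$ for almost all $\ell$.
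\end{cor}

\begin{proof} By \cite[\S 2.6]{katz_padic} we can write $h=\sum_{i\ge0}b_iE_{p-1}^{-i}$. Here $b_i$ is a classical form of weight $k_0+i(p-1)$ whose coefficients have valuation at least $\eta i-O(1)$, for some $\eta>0$. Modulo $p^m$ only the terms with $i=O(m)$ contribute. Since $E_{p-1}\equiv1\pmod p$, in these terms we may replace $E_{p-1}^{-i}$ by a polynomial of degree $m+O(1)$ in $E_{p-1}$. So $h$ has linear rate, and $[z]h=z^{k_0}h$ by Theorem \ref{thm:katz}.

Increase $c$ so that $k_0+2c\ge1$, increase $\alpha$ slightly, and take $K$ and $S$ large enough. Consider the eigensystem $\lambda(T_\ell)=\ell^ca_\ell$, $\lambda(D_\ell)=\chi_0(\ell)\ell^{k_0+2c-1}$. We have
$$
f_\lambda=\theta^c\prod_{\ell\in S}(1-V_\ell U_\ell)\,h .
$$
The operator on the right preserves congruences. It maps quasimodular forms of a given level to quasimodular forms of a fixed larger level, and it raises weights by $2c$. Hence $\lambda$ satisfies both hypotheses of Proposition \ref{prop:engine}.
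\end{proof}

The twist cannot be omitted here. For even $k\ge4$, the overconvergent Eisenstein series of weight $2-k$ has the eigenvalues $1+\ell^{1-k}=\ell^{1-k}(1+\ell^{k-1})$.

\end{document}
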